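\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,fullpage}
\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\HH}{\mathbb H}
\newcommand{\oH}{\overline{\mathbb H}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Exp}{\operatorname{Exp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pf}[1]{\noindent{\bf #1:} }
\newcommand{\qed}{\hfill$\Box$\bigskip}

\begin{document}

\begin{center}
{\Large\bf Invariant Measures and Small Cycles near Cremer Points}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove P\'erez-Marco's conjecture on the unique ergodicity of hedgehogs, for every holomorphic germ and every irrational rotation number. We also prove that near a Cremer point without small cycles, every non-escaping orbit lies in a hedgehog. Hence small cycles exist exactly when every neighborhood of the point carries an invariant probability measure other than the Dirac mass.
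\end{abstract}

\section{Introduction.}

A Cremer point is an irrationally indifferent fixed point near which a holomorphic map is not conjugate to a rotation. The basic problem about such a point is to describe the orbits that stay close to it. Two sources of such orbits are known.
\medskip

The first is periodic orbits. The point is {\it approximated by small cycles} if each of its neighborhoods contains infinitely many cycles. J.~Kiwi \cite{Ki} showed that a polynomial with such a Cremer point has a critical point which is not accessible from the complement of the Julia set. Quadratic Cremer points always have small cycles, by J.-C.~Yoccoz \cite{Yo}, but R.~P\'erez-Marco \cite{PM93} constructed Cremer germs that have none.
\medskip

The second source is always present. P\'erez-Marco \cite{PM97} proved that the fixed point lies in non-trivial invariant continua, the {\it hedgehogs} (see Section~2). These can be very wild: they may have positive area \cite{Bi} or be bounded by a pseudo-circle \cite{Ch}. He conjectured that their dynamics is nevertheless uniquely ergodic (see \cite{AC}). In this paper we prove the conjecture. We place the fixed point at $0$.

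\begin{theo}
Let $K$ be a hedgehog of a holomorphic map $f$ with an irrationally indifferent fixed point at $0$.

{\rm (1)} If $0$ is a Cremer point, then the Dirac mass $\delta_0$ is the only invariant probability measure on $K$.

{\rm (2)} If $0$ is a Siegel point, then the only invariant probability measure on $\partial K$ is the harmonic measure, seen from $0$, of the component of the interior of $K$ that contains $0$.
\end{theo}

Thus every orbit in a Cremer hedgehog spends asymptotically all of its time near the fixed point. In the Siegel case we obtain minimality of the boundary, with no assumption on its topology.

\begin{coro}
Let $f$ be univalent in a simply connected domain $\Omega$, and let $\Delta$ be a Siegel disc of $f$ compactly contained in $\Omega$. Then $f|_{\partial\Delta}$ is uniquely ergodic, and every orbit in $\partial \Delta$ is dense in $\partial\Delta$.
\end{coro}

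Our second theorem says that when cycles are absent, hedgehogs account for all the orbits that do not escape.

\begin{theo}
There is an absolute constant $r>0$ with the following property. Let $f$ be univalent in the unit disc $\D$, with an irrationally indifferent fixed point at $0$. If $\{0\}$ is the only cycle contained in $\D$, then some hedgehog of $f$ contains every point whose forward orbit stays in $\{|z|\le r\}$.
\end{theo}

Together the two theorems give an ergodic characterization of the hypothesis of \cite{Ki}.

\begin{coro}
For a Cremer point, exactly one of the following holds.

{\rm (1)} It is approximated by small cycles.

{\rm (2)} It has a neighborhood $U$ on which $\delta_0$ is the only invariant probability measure.

\noindent
In case {\rm (2)}, if $U$ is small, all forward orbits contained in $U$ lie in one hedgehog, and their time averages converge uniformly to $\delta_0$.
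\end{coro}

A.~Avila and D.~Cheraghi \cite{AC} proved P\'erez-Marco's conjecture for the polynomials $e^{2\pi i\theta}z+z^2$ with $\theta$ of high type, using near-parabolic renormalization. This is the only earlier case we know of. Their theorem also covers the postcritical set, which contains the critical point and is outside the scope of Theorem~1.1. Recently, a priori bounds have been obtained for all neutral quadratic polynomials \cite{DL} and for a class of polynomials of higher degree \cite{DLZ}. Our arguments are local, and use neither these bounds nor any condition on $\theta$.
\medskip

The closest result to Theorem~1.3 is in \cite{PM93}. Let $q_n$ be the denominators of the convergents of $\theta$. P\'erez-Marco showed that Cremer points have small cycles if $\sum q_n^{-1}\log\log q_{n+1}<\infty$. When the series diverges, he constructed Cremer germs for which every non-escaping orbit accumulates at the fixed point. By Corollary~1.4, this behavior is forced on every Cremer germ without small cycles. We do not address whether such a germ can be a polynomial.
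\bigskip

\noindent
The remaining sections are arranged in this way.
\smallskip

Section 2 collects definitions and the results we quote.
\smallskip

Section 3 contains two estimates. The first concerns a simple version of P\'erez-Marco's quasi-invariant curves \cite{PM20}. He combined such curves with the maximum principle to prove that $f^{q_n}$ tends to the identity on a hedgehog. The second compares a map close to the identity with a vector field. As in \cite{PM93}, the absence of cycles enters through Harnack's inequality for the logarithm of the displacement.
\smallskip

Section 4 has the proofs of the main results. For Theorem~1.1, we show that the time averages of a harmonic function are almost constant on a curve around $K$, and therefore inside it. For Theorem~1.3, we use the sector renormalization of Douady, Ghys and Yoccoz \cite{Yo}. The point is that a non-escaping orbit forces the renormalization to be defined on a domain containing that orbit, however small the rotation number is.

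\section{Cremer Points and Hedgehogs.}

Let $f(z)=e^{2\pi i\theta}z+O(z^2)$ with $\theta$ irrational. The origin is a {\it Siegel point} if $f$ is holomorphically conjugate to a rotation near it, and a {\it Cremer point} otherwise. The {\it Siegel disc} is the largest simply connected domain around $0$ on which $f$ is conjugate to a rotation.
\medskip

A compact set in $\C$ is {\it full} if its complement is connected. By a {\it hedgehog} we mean a full compact connected set $K\ne\{0\}$ containing $0$, such that $f$ is univalent in a neighborhood of $K$ and $f(K)=K$. (These are the Siegel compacta of \cite{PM97}.) The boundary $\partial K$ is then invariant. If $0$ is interior to $K$, the iterates of $f$ are bounded near $0$, so $0$ is a Siegel point. Conversely, at a Siegel point $K$ meets every small invariant circle and hence contains it. So $0$ is a Cremer point if and only if $0\in\partial K$.
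\medskip

Write $\HH_t=\{\im z>t\}$ and $\HH=\HH_0$. We use two results from \cite{PM97}.

\begin{theo}[P\'erez-Marco]
{\rm (a)} If $f$ and $f^{-1}$ are univalent in a neighborhood of a closed round disc $\overline D$ centered at $0$, then $\overline D$ contains a hedgehog that meets $\partial D$.

{\rm (b)} Let $K$ be a hedgehog and $h:\HH/\Z\to\C\smallsetminus K$ a conformal isomorphism. Then $h^{-1}\circ f\circ h$ extends across $\R/\Z$ to an orientation preserving analytic circle diffeomorphism with rotation number $\pm\theta$.
\end{theo}

We also use the {\it Walsh--Lebesgue theorem} \cite[Chapter II]{Ga}: if $K$ is compact and full, every continuous real function on $\partial K$ is a uniform limit on $\partial K$ of harmonic polynomials.
\bigskip

For Theorem 1.3 we work in the logarithmic coordinate given by $\Exp(z)=e^{2\pi iz}$. Let $\mathcal S$ be the set of univalent maps $F:\HH\to\C$ such that $F(z+1)=F(z)+1$ and $F(z)-z$ tends to an irrational real number $\theta$ as $\im z\to\infty$. These are exactly the lifts of the univalent maps $f:\D\to\C$ with an irrationally indifferent fixed point at $0$. By Koebe's distortion theorem,
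\begin{equation}\label{koebe}
|F(z)-z-\theta|\le Ce^{-2\pi\im z}\qquad\text{on }\HH_1,
\end{equation}
with $C$ absolute. Call $F$ {\it cycle-free} if $\{0\}$ is the only cycle of $f$ contained in $\D$. Equivalently, no orbit of $F$ in $\HH$ is periodic modulo $1$.
\medskip

Fix a large integer $M$. Let $D$ be the disc of radius $e^{-2\pi(M-1)}$ around $0$. Let $X$ be the set of points having a two-sided $f$-orbit in $\overline D$, and let $K$ be the component of $X$ containing $0$. Put
$$\Lambda(F)=\Exp^{-1}(X),\qquad K(F)=\Exp^{-1}(K).$$
Thus $\Lambda(F)$ is the set of points having a two-sided $F$-orbit in $\oH_{M-1}$.

\begin{lem}\label{unb}
The set $K$ is a hedgehog, and $K(F)$ is the union of the unbounded components of $\Lambda(F)$. Every point of $\oH_M$ is within distance $1$ of $K(F)$.
\end{lem}

\pf{Proof} By Koebe's theorem $f^{-1}$ is defined near $\overline D$. The set $X$ is compact, and $f$ maps it homeomorphically onto itself. It is full: on a bounded component of its complement, the maximum principle would show inductively that all the maps $f^{\pm n}$ take values in $\overline D$. So the components of $X$ are full. By Theorem~2.1(a), $K$ meets $\partial D$. Hence $K$ is a hedgehog, and the $1$-periodic set $K(F)$ meets every horizontal line in $\oH_{M-1}$. This gives the last assertion.

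Any other component of $X$ has a simply connected neighborhood missing $0$, so the components of its preimage under $\Exp$ are compact. Thus the unbounded components of $\Lambda(F)$ lie in $K(F)$. Conversely, a bounded component of the closed set $K(F)$ would lie in a compact, relatively open subset $A$ of $K(F)$. Then $\Exp(A)$ would be open and closed in $K$ and would miss $0$, which is impossible.\qed

\section{Matching and Shadowing Lemmas.}

We first show that any two points of a suitable curve near the circle have almost the same orbit, up to order. Let $g$ be a lift to $\R$ of an orientation preserving analytic circle diffeomorphism, extended holomorphically to a strip. Assume that its rotation number $\rho$ is irrational, with convergents $p_n/q_n$.

\begin{lem}\label{match}
There are a constant $C_g$ and, for all large $n$, continuous $1$-periodic functions $s_n>0$ with $\max s_n\to0$, such that the following holds for $q=q_{n+1}$ and $\gamma(x)=x+is_n(x)$.

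{\rm (1)} If $0<y\le s_n(x)$ and $0\le j\le q$, then $g^j(x+iy)$ is defined and $0<\im g^j(x+iy)\le C_g\max s_n$.

{\rm (2)} For all $x,x'\in\R$ there is a permutation $\kappa$ of $\{0,\dots,q-1\}$ such that, for each $j$, the hyperbolic distance in $\HH/\Z$ between $g^j(\gamma(x))$ and $g^{\kappa(j)}(\gamma(x'))$ is at most $C_g$.
\end{lem}

\pf{Proof} Choose $A\ge1$ and a strip around $\R$ in which $|g''/g'|\le A$. Let $I(x)$ be the interval with endpoints $x$ and $g^{q_n}(x)-p_n$, and let $m(x)$ be its length. We use three facts of Denjoy's theory \cite[Chapter I]{MS}.
\smallskip

(a) There is an increasing homeomorphism $\chi$ of $\R$, commuting with $x\mapsto x+1$, such that $\chi\circ g=\chi+\rho$. In particular $\max m\to0$ as $n\to\infty$.

(b) $e^{-A}\le (g^{q_n})'\le e^A$ on $\R$.

(c) The intervals $g^j(I(x))=I(g^j(x))$, $0\le j<q$, have disjoint interiors modulo $1$.
\smallskip

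By (c), $\sum_{j<q}m(g^j(x))\le1$. So for $j\le q$ the distortion of $g^j$ on $I(x)$ is at most $e^A$, and
\begin{equation}\label{real}
e^{-A}\le\frac{(g^j)'(x)\,m(x)}{m(g^j(x))}\le e^A .
\end{equation}
Put $c=e^{-A}/(20A)$ and $s_n=cm$. We claim that for $n$ large and $j\le q$, the map $g^j$ is defined on the disc $|\zeta-x|\le s_n(x)$ and satisfies there
$$\left|\log\frac{(g^j)'(\zeta)}{(g^j)'(x)}\right|\le\frac1{10}.$$
Indeed, if this holds for all $k<j$, then (\ref{real}) gives $|g^k(\zeta)-g^k(x)|\le2ce^Am(g^k(x))$. These points lie in the strip, and the chain rule bounds the logarithm by $2cAe^A=1/10$.

It follows that $g^j(x+iy)=g^j(x)+iy\,(g^j)'(x)(1+\epsilon)$ with $|\epsilon|<1/8$, for $0<y\le s_n(x)$. With (\ref{real}) this proves (1). It also shows that $g^j(\gamma(x))$ is at bounded hyperbolic distance from $\gamma(g^j(x))$. Here and below, bounds depend only on $g$.
\medskip

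Let $\beta=|q_n\rho-p_n|$, and suppose that $|\chi(x)-\chi(x')|\le\beta$. After exchanging the two points if necessary, $x'\in I(x)$. Then $I(x')$ lies in the union of $I(x)$ and the adjacent interval, its image under $g^{q_n}-p_n$. Likewise $I(x)$ lies in the union of $I(x')$ and its preimage. By (b), the ratio $m(x')/m(x)$ is bounded above and below. Since $|x-x'|\le m(x)$, the points $\gamma(x)$ and $\gamma(x')$ are at bounded hyperbolic distance. In three steps, the same holds when $|\chi(x)-\chi(x')|\le3\beta$.

Now let $x,x'$ be arbitrary, and put $p=p_{n+1}$. We have $|j\rho-jp/q|<\beta$ for $0\le j<q$, and $1/(2q)<\beta$. Choose $k$ so that $kp/q$ is within $1/(2q)$ of $\chi(x)-\chi(x')$ modulo $1$. Let $\kappa(j)=j+k$ modulo $q$. Then $\chi(g^j(x))$ and $\chi(g^{\kappa(j)}(x'))$ are within $3\beta$ modulo $1$, and (2) follows.\qed

We turn to maps close to the identity. From now on $C$ and $O(\cdot)$ refer to absolute constants, independent of $M$, and $y$ stands for $\im z$. For the rest of this section $G(z)=z+\xi(z)$, where $\xi$ is holomorphic and $1$-periodic on $\HH_{M-5}$, and
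\begin{equation}\label{hyp}
\xi\ \text{has no zeros},\qquad |\xi(z)-\alpha|\le e^{-6y},\qquad 0<\alpha<M^{-2}.
\end{equation}
No lower bound on $\alpha$ is assumed. We have $|\xi|\le2M^{-2}$, so $L=\log(1/|\xi|)$ is a large positive harmonic function. We apply Carath\'eodory's coefficient inequality to $-\log\xi$ on discs of radius $1$. On $\HH_{M-4}$ it gives $|(\log\xi)'|\le2L$ and $|(\log\xi)''|\le4L$. Together with Cauchy's estimates, this yields
\begin{equation}\label{der}
|\xi'|\le C\min\{L|\xi|,\,e^{-6y}\},\qquad |\xi''|\le C\min\{L^2|\xi|,\,e^{-6y}\}.
\end{equation}

On $\HH_{M-4}$ consider the vector field $v=\xi/(1+\xi'/2)$, which satisfies $0<|v|\le3M^{-2}$. Let $\Phi$ be a primitive of $1/v$, and put $\ell=1/\alpha$. Since $1/v$ is periodic and tends to $\ell$ exponentially as $y\to\infty$, the function $\Phi(z)-\ell z$ is a holomorphic function of $\Exp(z)$, including at $0$. In particular
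$$\Phi(z+1)=\Phi(z)+\ell,$$
and $\im\Phi$ is well defined on the cylinder. For $\tau\in\C$, let $\phi_\tau$ be the time one map of $\tau v$, so that $\Phi\circ\phi_\tau=\Phi+\tau$. A {\it trajectory} is a curve $z(t)=\phi_t(z(0))$ with $t$ real. Finally, put
$$E=\Phi\circ G-\Phi-1,\qquad b=\frac{e^{-3y}|\xi|}{L},\qquad W=\frac1{200L|\xi|}.$$
Since $|\xi|\le 2M^{-2}$, we have $W\ge10$ for $M$ large.

\begin{lem}\label{box}
Let $z\in\HH_{M-3}$, and let $B$ be the disc of radius $1/(100L(z))$ around $z$.

{\rm (1)} On $B$ we have $|v/\xi(z)-1|\le1/10$ and $b(z)/2\le b\le2b(z)$. In particular $\Phi$ is injective on $B$, and $\phi_\tau(z)\in B$ for $|\tau|\le W(z)$.

{\rm (2)} $|E(z)|\le Cb(z)$.
\end{lem}

\pf{Proof} Since $|\nabla L|\le2L$, we have $L\le2L(z)$ on $B$. So $|\log(\xi/\xi(z))|\le1/25$ on $B$, and (1) follows.

The segment $z_t=z+t\xi(z)$, $0\le t\le1$, lies in $B$. Put $a=\xi'(z)$ and $a_2=|\xi(z)|\sup_B|\xi''|$. Then $\xi(z_t)/\xi(z)=1+ta+O(a_2)$ and $\xi'(z_t)=a+O(a_2)$. Therefore
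$$1+E(z)=\int_0^1\frac{1+\xi'(z_t)/2}{\xi(z_t)/\xi(z)}\,dt=\int_0^1\left(1+\frac a2-ta\right)dt+O(|a|^2+a_2)=1+O(|a|^2+a_2).$$
Using both bounds in (\ref{der}), we get $|a|^2\le C(L|\xi|)^{3/2}e^{-3y}$ and $a_2\le CL|\xi|^{3/2}e^{-3y}$. As $L^{5/2}|\xi|^{1/2}$ is bounded, (2) follows.\qed

The next lemma says that $G$ follows $v$ along a whole trajectory, with an error that does not depend on how long the trajectory takes.

\begin{lem}\label{shadow}
Let $z(t)$, $0\le t\le T$, be a trajectory in $\HH_{M-2}$ which is injective modulo $1$ on $[0,T)$. Then $\int_0^Tb(z(t))\,dt\le Ce^{-3M}$. Moreover, for all integers $0\le j\le T$,
$$G^j(z(0))=\phi_{\tau_j}(z(j))\qquad\text{with}\quad|\tau_j|\le\eps,$$
where $\eps$ is an absolute constant times $e^{-3M}$.
\end{lem}

\pf{Proof} Consider the map $(t,s)\mapsto\phi_{is}(z(t))$, for $0\le t<T$ and $0\le s\le W(z(t))$. It is injective modulo $1$. Indeed, $\im\Phi$ is constant along the trajectory, so its value at the image point determines $s$. Flowing back then determines $z(t)$ modulo $1$, and hence $t$.

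The Jacobian of this map is $|v|^2$. By Lemma~\ref{box}(1) and a change of variables,
$$\frac1{200}\int_0^Tb(z(t))\,dt=\int_0^T\big(W|\xi|^2e^{-3y}\big)(z(t))\,dt\le C\int_{M-3}^\infty e^{-3y}\,dy\le Ce^{-3M}.$$

Now put $\tau_0=0$, and suppose that $z'=G^j(z(0))$ equals $\phi_{\tau_j}(z(j))$, with $|\tau_j|\le1$ and $j+1\le T$. Let $\tau_{j+1}=\tau_j+E(z')$. The points $G(z')$ and $\phi_{\tau_{j+1}}(z(j+1))$ lie in the disc $B$ around $z(j)$, and $\Phi$ takes the same value at both. So they coincide. By Lemma~\ref{box},
$$|\tau_{j+1}-\tau_j|\le Cb(z')\le C\int_j^{j+1}b(z(t))\,dt .$$
The second assertion follows by induction.\qed

As a consequence, a non-escaping orbit lies well inside the region filled by closed trajectories.

\begin{lem}\label{center}
Suppose that the forward $G$-orbit of $x$ lies in $\oH_M$. After adding a constant to $\Phi$, there is a univalent map $\Psi:\HH\to\HH_{M-1/2}$ such that:

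{\rm (1)} $\Phi\circ\Psi$ is the identity, $\Psi(w+\ell)=\Psi(w)+1$, and $|\Psi'|\le3M^{-2}$.

{\rm (2)} The orbit of $x$ lies in $\Psi(\oH_{2M})$, and $\re\Phi(x)=0$.
\end{lem}

\pf{Proof} Let $z(0)$ be a point of the orbit. Follow its trajectory until the first time $T$ at which it either reaches the height $M-1/4$ or closes up modulo $1$.

This time is finite. Otherwise, since $\im\Phi$ is constant on the trajectory and tends to $\infty$ with $y$, the trajectory would stay in a compact part of the cylinder. There $b$ is bounded below, which contradicts Lemma~\ref{shadow}.

The height $M-1/4$ is not reached, because Lemma~\ref{shadow} puts a point of the orbit within $6M^{-2}$ of $z(T)$. Hence the trajectory closes up: $z(T)=z(0)+k$ with $k\in\Z$. Applying $\Phi$ gives $T=k\ell$. The closed curve is simple in the cylinder, so $k=1$.
\medskip

The curve $z^*(t)=\phi_{-2Mi}(z(t))$ stays within $6/M$ of this trajectory. It is therefore a well defined trajectory in $\HH_{M-1/2}$, with $z^*(t+\ell)=z^*(t)+1$. Its image under $\Exp$ is a Jordan curve around $0$. Regarded as a function of $\Exp(z)$, the function $e^{2\pi i\alpha\Phi}$ has constant modulus on this curve, and its only zero inside is a simple zero at $0$. So it maps the inside conformally onto a round disc.

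This means that $\Phi$ maps the region above $z^*$ conformally onto the half-plane
$$\im w>\im\Phi(z(0))-2M.$$
The region contains $z(0)=\phi_{2Mi}(z^*(0))$.

The inverse maps obtained from different points of the orbit agree for large $\im w$. So they define a single inverse $\Psi$ on the union of these half-planes. Note that $\im\Phi$ is bounded below on $\oH_M$. Normalize $\Phi$ so that the infimum of $\im\Phi$ on the orbit is $2M$ and $\re\Phi(x)=0$. Since $\Psi'=v\circ\Psi$, all the assertions hold.\qed

\section{Invariant Measures and Non-escaping Points.}

We begin with unique ergodicity.
\medskip

\noindent
{\bf Theorem 1.1} {\it Let $K$ be a hedgehog of $f$. If $0$ is a Cremer point, then $\delta_0$ is the only invariant probability measure on $K$. If $0$ is a Siegel point, then the only invariant probability measure on $\partial K$ is the harmonic measure, seen from $0$, of the component of the interior of $K$ that contains $0$.}
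\medskip

\pf{Proof of Theorem 1.1} Let $h$ be as in Theorem~2.1(b). Apply Lemma~\ref{match} to a lift $g$ of the circle map. The set
$$K_n=K\cup h\big(\{x+iy:0<y\le s_n(x)\}\big)$$
is a closed Jordan domain bounded by $h(\gamma(\R))$. By Lemma~\ref{match}(1), for $n$ large the iterates $f^j$, $0\le j\le q=q_{n+1}$, are holomorphic near $K_n$ and map $K_n$ into a fixed bounded set.

For $\im\zeta<1/2$, the area inequality on the disc of radius $\im\zeta$ around $\zeta$ gives
$$\pi(\im\zeta)^2|h'(\zeta)|^2\le\operatorname{area}h\big(\{\zeta':0<\im\zeta'<2\im\zeta\}\big).$$
The right side tends to $0$ with $\im\zeta$. So two points close to $\R/\Z$ and at bounded hyperbolic distance have images under $h$ that are close in the Euclidean metric. By Lemma~\ref{match}(2), there are numbers $d_n\to0$ with the following property. For any $z,z'\in\partial K_n$ there is a permutation $\kappa$ such that
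$$|f^j(z)-f^{\kappa(j)}(z')|\le d_n\qquad(0\le j<q).$$

Let $u$ be a harmonic polynomial, and consider the time average
$$u_n=\frac1q\sum_{j=0}^{q-1}u\circ f^j .$$
Its oscillation on $\partial K_n$ tends to $0$. Since $u_n$ is harmonic near $K_n$, its oscillation on $K_n$ tends to $0$ too. But $u_n(0)=u(0)$. Hence $u_n\to u(0)$ uniformly on $K$. If $\mu$ is an invariant probability measure on $K$, then $\int u\,d\mu=\int u_n\,d\mu$, and therefore
\begin{equation}\label{rep}
\int u\,d\mu=u(0)\qquad\text{for every harmonic polynomial }u.
\end{equation}

Suppose that $0$ is a Cremer point, so that $0\in\partial K$. By the Walsh--Lebesgue theorem, given $\epsilon>0$ there is a harmonic polynomial $u$ with $|z|\le u(z)\le|z|+\epsilon$ on $\partial K$. Since $|z|$ is subharmonic, $|z|\le u(z)$ on all of $K$. By (\ref{rep}), $\int|z|\,d\mu\le u(0)\le\epsilon$. Hence $\mu=\delta_0$.
\medskip

Suppose that $0$ is a Siegel point. The compact invariant set $\partial K$ carries some invariant probability measure. By the Walsh--Lebesgue theorem, at most one probability measure on $\partial K$ satisfies (\ref{rep}). The harmonic measure in the statement is carried by $\partial K$ and satisfies (\ref{rep}). So it is the only invariant one.\qed

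\pf{Proof of Corollary 1.2} Let $K$ be the union of $\overline\Delta$ and the bounded components of its complement. Then $K\subset\Omega$. Since $f$ is a homeomorphism between simply connected domains, $f(K)=K$. Thus $K$ is a hedgehog.

The component of the interior of $K$ containing $\Delta$ is simply connected and invariant, so $f$ is conjugate to a rotation on it. By maximality it equals $\Delta$. Hence $\partial K=\partial\Delta$, and by Theorem~1.1 the harmonic measure of $\Delta$ is the only invariant probability measure on $\partial\Delta$. As $\Delta$ is simply connected, the support of this measure is all of $\partial\Delta$. The closure of any forward orbit in $\partial\Delta$ carries an invariant probability measure, so it equals $\partial\Delta$.\qed

\noindent
{\bf Theorem 1.3} {\it There is an absolute constant $r>0$ such that, if $f$ is univalent in $\D$ with an irrationally indifferent fixed point at $0$ and no other cycle contained in $\D$, then some hedgehog contains every point whose forward orbit stays in $\{|z|\le r\}$.}
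\medskip

The theorem follows by repeating one renormalization step, which we state now and prove afterwards.

\begin{lem}\label{ren}
The following holds if $M$ is large enough. Let $F\in\mathcal S$ be cycle-free, and suppose that the forward $F$-orbit of $x$ lies in $\oH_M$. Then there are a cycle-free $F_1\in\mathcal S$ and a point $x_1$, whose forward $F_1$-orbit lies in $\oH_M$, such that
$$\dist(x,K(F))\le\tfrac12\dist(x_1,K(F_1)).$$
\end{lem}

\pf{Proof of Theorem 1.3} Take $r=e^{-2\pi M}$. Let $F$ be a lift of $f$, and let $x$ be a lift of a non-zero point whose forward orbit stays in $\{|z|\le r\}$. Applying Lemma~\ref{ren} $k$ times and then Lemma~\ref{unb}, we get $\dist(x,K(F))\le2^{-k}$. Since $K(F)$ is closed, $x\in K(F)$. So $\Exp(x)$ lies in the hedgehog $K$ of Lemma~\ref{unb}.\qed

\pf{Proof of Lemma \ref{ren}} We construct $F_1$ in Steps 1 and 2. In Steps 3 and 4 we compare its orbits and its hedgehog with those of $F$.
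\medskip

{\it Step 1: An iterate close to the identity.} By Dirichlet's theorem there are integers $p$ and $1\le q\le M^2$ such that $\alpha=q\theta-p$ satisfies $0<|\alpha|<M^{-2}$. Conjugating by $z\mapsto-\bar z$ if necessary, we may assume $\alpha>0$. By (\ref{koebe}) and induction,
\begin{equation}\label{iter}
|F^j(z)-z-j\theta|\le CM^2e^{-2\pi y}\le e^{-6y}\qquad(z\in\HH_{M-5},\ 0\le j\le q).
\end{equation}
The map $G=F^q-p$ has no fixed point in $\HH_{M-5}$, because $F$ is cycle-free. So $G$ satisfies (\ref{hyp}). The $G$-orbit of $x$ lies in $\oH_M$. Let $\Phi$ and $\Psi$ be given by Lemma~\ref{center}, and put
$$\tilde G=\Phi\circ G\circ\Psi,\qquad w_0=\Phi(x).$$
The map $\tilde G$ commutes with $w\mapsto w+\ell$.

Apply Lemma~\ref{shadow} to the trajectories $\Psi(w+t)$, $0\le t\le\ell$. It shows that $\Psi\circ\tilde G=G\circ\Psi$ on $\HH_1$, so $\tilde G$ is univalent there. It also shows that $\tilde G^j$ is within $\eps$ of the translation by $j$ on $\HH_{3/2}$, for $0\le j\le\ell$. Composing a bounded number of times, inverting, and using Cauchy's estimate, we get
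\begin{equation}\label{trans}
\tilde G^j(w)=w+j+O(\eps),\qquad(\tilde G^j)'(w)=1+O(\eps)\qquad(w\in\HH_3,\ |j|\le4\ell).
\end{equation}
The errors tend to $0$ as $\im w\to\infty$, because $E$ does.
\medskip

{\it Step 2: The return map.} On the half-strip $V=\{|\re\omega|<3\ell,\ \im\omega>4\}$ define
$$\eta(j+t+is)=\tilde G^j\big((1-t)\,is+t\,\tilde G(is)\big)\qquad(j\in\Z,\ 0\le t\le1).$$
Then $\eta(\omega+1)=\tilde G(\eta(\omega))$, and $\eta$ is the identity on the imaginary axis. By (\ref{trans}), $\eta(\omega)-\omega$ and its first derivatives are $O(\eps)$ and tend to $0$ as $\im\omega\to\infty$. As $V$ is convex, $\eta$ is a quasiconformal embedding. Its Beltrami coefficient $\nu$ is $1$-periodic. Extend $\nu$ periodically to $\HH_4$, and by $0$ to the rest of $\C$.

For $|\re\omega|<\ell$ and $\im\omega>6$, define $R(\omega)$ by
\begin{equation}\label{defR}
\eta(R(\omega))=\eta(\omega)-\ell .
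\end{equation}
Since $\tilde G$ commutes with the translation by $\ell$, we have $R(\omega+1)=R(\omega)+1$. This relation extends $R$ to $\HH_6$. The extension preserves $\nu$ and satisfies $R(\omega)=\omega-\ell+O(\eps)$, where the error tends to $0$ as $\im\omega\to\infty$. It is injective, since two points with the same image are $O(\eps)$ apart and have integer translates in the region where (\ref{defR}) holds.

Let $\sigma$ be the quasiconformal homeomorphism of $\C$ with Beltrami coefficient $\nu$ such that $\sigma(7i)=0$ and $\sigma(7i+1)=1$. It commutes with the unit translation. For each $\omega$, the map
$$\sigma_\omega(\zeta)=\sigma(\omega+\zeta)-\sigma(\omega)$$
fixes $0$ and $1$ and has Beltrami coefficient $O(\eps)$. By compactness of normalized quasiconformal maps,
\begin{equation}\label{qc}
|\sigma_\omega(\zeta)-\zeta|\le1/100\qquad(|\zeta|\le3)
\end{equation}
if $M$ is large. Also, $\sigma_\omega$ tends to the identity locally uniformly as $\im\omega\to\infty$, since its Beltrami coefficient tends to $0$ pointwise. From (\ref{qc}) we get
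\begin{equation}\label{heights}
\sigma^{-1}(\HH)\subset\HH_6,\qquad\sigma^{-1}(\oH_{M-1})\subset\HH_7,\qquad\sigma(\oH_{2M-1})\subset\oH_M .
\end{equation}

Define $F_1=\sigma\circ R\circ\sigma^{-1}$ on $\HH$, and $x_1=\sigma(w_0)$. The map $F_1$ is holomorphic and injective, and it commutes with the unit translation. Moreover,
$$F_1(\sigma(\omega))-\sigma(\omega)=\sigma_\omega(R(\omega)-\omega)\longrightarrow-\ell\qquad\text{as }\im\omega\to\infty.$$
Since $\ell$ is irrational, $F_1\in\mathcal S$.
\medskip

{\it Step 3: Forward orbits.} Let $\omega\in\HH_6$ with $0\le\re\omega<1$. Choose the integer $n$ such that $\omega'=R(\omega)+n$ has $0\le\re\omega'<1$. Then $1\le n\le\ell+2$, and (\ref{defR}) gives
\begin{equation}\label{return}
\eta(\omega')=\tilde G^n(\eta(\omega))-\ell .
\end{equation}
An orbit of $F_1$ in $\HH$ that is periodic modulo $1$ would give a periodic point of $\omega\mapsto\omega'$. By (\ref{return}), its image under $\Psi\circ\eta$ would be periodic modulo $1$ under $G$, and hence under $F$. So $F_1$ is cycle-free.

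Next, $\eta(w_0)=w_0$, and the forward $\tilde G$-orbit of $w_0$ lies in $\oH_{2M}$. By (\ref{return}) and induction, $\eta$ maps every iterate of $w_0$ under $\omega\mapsto\omega'$ to a real translate of a point of this orbit. So the forward $R$-orbit of $w_0$ is defined and lies in $\oH_{2M-1}$. By (\ref{heights}), the forward $F_1$-orbit of $x_1$ lies in $\oH_M$.
\medskip

{\it Step 4: Hedgehogs.} The set $Z=\sigma^{-1}(\Lambda(F_1))$ lies in $\HH_7$, and $R(Z)=Z=Z+1$. For $\omega\in Z$, choose $k\in\Z$ with $|\re R^k(\omega)|<\ell$, and put
$$\hat\eta(\omega)=\eta(R^k(\omega))+k\ell .$$
Each application of $R$ lowers the real part by $\ell+O(\eps)$. So such integers $k$ exist and are consecutive, and by (\ref{defR}) the value does not depend on the choice. Thus $\hat\eta:Z\to\HH_6$ is continuous, and it agrees with $\eta$ where $|\re\omega|<\ell$. Choosing a $k$ that serves for both $\omega$ and $\omega+1$, we see that
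$$\hat\eta(\omega+1)=\tilde G(\hat\eta(\omega)).$$
Therefore every point of $\Psi(\hat\eta(Z))$ has a two-sided $G$-orbit in $\HH_{M-1/2}$. By (\ref{iter}), it has a two-sided $F$-orbit in $\oH_{M-1}$. So the continuous map $\Psi\circ\hat\eta\circ\sigma^{-1}$ sends $\Lambda(F_1)$ into $\Lambda(F)$.

This map sends unbounded sets to unbounded sets. Indeed, a bound on $\Psi(\hat\eta(\omega))$ gives a bound on $\hat\eta(\omega)$, by applying $\Phi$. This in turn bounds $k$ and $R^k(\omega)$, and hence $\omega$. By Lemma~\ref{unb}, the map sends $K(F_1)$ into $K(F)$.

Finally, let $z_1$ be a point of $K(F_1)$ nearest to $x_1$. By Lemma~\ref{unb}, $|z_1-x_1|\le1$. By (\ref{qc}), $\sigma^{-1}$ maps the disc $|\zeta-x_1|<2$ into the disc of radius $3$ around $w_0$. On the former disc, $\Pi=\Psi\circ\eta\circ\sigma^{-1}$ is holomorphic, because $\eta$ and $\sigma$ have the same Beltrami coefficient. We have $\Pi(x_1)=x$ and $\Pi(z_1)\in K(F)$. Since $|\Psi'|\le3M^{-2}$, the values of $\Pi$ on this disc lie within $12M^{-2}$ of $x$. The Schwarz lemma gives
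$$\dist(x,K(F))\le|\Pi(z_1)-x|\le6M^{-2}|z_1-x_1|\le\tfrac12\dist(x_1,K(F_1)).$$
\qed

\pf{Proof of Corollary 1.4} If (1) holds, every neighborhood of $0$ contains a cycle other than $\{0\}$. The uniform measure on that cycle shows that (2) fails.

If (1) fails, some disc around $0$ on which $f$ is univalent contains no cycle other than $\{0\}$. Rescale this disc to $\D$, and let $U=\{|z|<r\}$. By Theorem~1.3, all forward orbits contained in $U$ lie in one hedgehog $K$. For an invariant probability measure on $U$, almost every forward orbit is contained in $U$. So the measure is carried by $K$, and it equals $\delta_0$ by Theorem~1.1. Uniform convergence of the time averages follows from the unique ergodicity of $f$ on the compact set $K$.\qed

\begin{thebibliography}{PM20}

\bibitem[AC]{AC} A.~Avila and D.~Cheraghi, Statistical properties of quadratic polynomials with a neutral fixed point, {\it J. Eur. Math. Soc.} 20 (2018).

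\bibitem[Bi]{Bi} K.~Biswas, Positive area and inaccessible fixed points for hedgehogs, {\it Ergodic Theory Dynam. Systems} 36 (2016).

\bibitem[Ch]{Ch} A.~Ch\'eritat, Relatively compact Siegel disks with non-locally connected boundaries, {\it Math. Ann.} 349 (2011).

\bibitem[DL]{DL} D.~Dudko and M.~Lyubich, Uniform a priori bounds for neutral renormalization, preprint, 2022.

\bibitem[DLZ]{DLZ} D.~Dudko, Y.~Luo and R.~Zhang, Multicritical pseudo-Siegel bounds and the optimality of the Brjuno condition for all neutral polynomials, arXiv:2610.37468.

\bibitem[Ga]{Ga} T.~W.~Gamelin, {\it Uniform Algebras}, Prentice-Hall, 1969.

\bibitem[Ki]{Ki} J.~Kiwi, Non-accessible critical points of Cremer polynomials, Stony Brook IMS Preprint 1995/2, arXiv:math/9502235.

\bibitem[MS]{MS} W.~de Melo and S.~van Strien, {\it One-Dimensional Dynamics}, Springer, 1993.

\bibitem[PM93]{PM93} R.~P\'erez-Marco, Sur les dynamiques holomorphes non lin\'earisables et une conjecture de V.~I.~Arnold, {\it Ann. Sci. \'Ecole Norm. Sup.} 26 (1993).

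\bibitem[PM97]{PM97} R.~P\'erez-Marco, Fixed points and circle maps, {\it Acta Math.} 179 (1997).

\bibitem[PM20]{PM20} R.~P\'erez-Marco, On quasi-invariant curves, {\it Ast\'erisque} 416 (2020).

\bibitem[Yo]{Yo} J.-C.~Yoccoz, Th\'eor\`eme de Siegel, nombres de Bruno et polyn\^omes quadratiques, {\it Ast\'erisque} 231 (1995).

\end{thebibliography}

\end{document}
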